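\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Intermediate curvature in all dimensions]{Intermediate curvature and the generalized Geroch conjecture in all dimensions}
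\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the two remaining cases, $m=2$ and $m=n-2$, of the Brendle--Hirsch--Johne generalization of Geroch's conjecture. In every dimension, $M^{n-m}\times\tor^m$ admits no metric of positive $m$-intermediate curvature for these $m$, and metrics of nonnegative $m$-intermediate curvature split. For $m=n-2$ we also allow arbitrary ends and prove a sharp width inequality. The main tool is a blow-up of weights and potentials along the singular sets of $\mu$-bubbles.
\end{abstract}
\maketitle

\section{Introduction}

A positive lower bound on curvature limits the number of directions in which a manifold can be large. The strength of the restriction depends on the curvature. By the Bonnet--Myers theorem, one circle factor already rules out positive Ricci curvature. For scalar curvature, the model obstruction is the torus $\tor^n$, as conjectured by Geroch and proved by Schoen--Yau \cite{SY79} and Gromov--Lawson \cite{GL80}. In both situations the borderline metrics split off a Euclidean factor.

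Brendle, Hirsch and Johne \cite{BHJ} placed these two theorems at the ends of one family. For $1\le m\le n-1$ and an orthonormal basis $e_1,\dots,e_n$ of a tangent space of $(N^n,g)$, the \emph{$m$-intermediate curvature} is
\[
 C_m(e_1,\dots,e_m)=\sum_{p=1}^m\sum_{q=p+1}^n\sec(e_p,e_q).
\]
We write $C_m>0$ or $C_m\ge0$ if the inequality holds for every basis at every point. Thus $C_1$ is the Ricci curvature, $2C_{n-1}$ is the scalar curvature $R$, and $C_2$ is the bi-Ricci curvature of Shen--Ye \cite{ShenYe}. Their work leads to the following problem.

\begin{question}\label{question}
For which pairs $(n,m)$ is it true that no product $M^{n-m}\times\tor^m$, with $M$ closed and oriented, admits a metric with $C_m>0$?
\end{question}

It is shown in \cite{BHJ} that all pairs with $n\le7$ have this property. The proof has an algebraic part, which needs $(m-2)(n-m-2)\le2$, and an analytic part, which needs minimizing hypersurfaces to be smooth. Xu \cite{Xu} showed that the algebraic condition is necessary. If it fails, that is, if $n\ge8$ and $3\le m\le n-3$, then $\sph^{n-m}\times\tor^m$ has a metric with $C_m>0$. This leaves the two infinite families $m=2$ and $m=n-2$, where the difficulty comes from singularities. Our main result covers both.

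\begin{theorem}\label{A}
Let $n\ge3$ and $m\in\{2,n-2\}$. Let $N^n$ be a closed connected oriented manifold with classes $\alpha_1,\dots,\alpha_m\in H^1(N;\Z)$ whose cup product is nonzero in $H^m(N;\R)$. If a metric $g$ on $N$ satisfies $C_m\ge0$, then $\Ric_g\ge0$ and the universal cover of $(N,g)$ is isometric to a product $X^{n-m}\times\R^m$. In particular, $N$ admits no metric with $C_m>0$.
\end{theorem}

The hypothesis holds whenever $N$ maps to $M^{n-m}\times\tor^m$ with nonzero degree. Together with \cite{BHJ,Xu} and the classical cases $m=1$ and $m=n-1$, this answers Question~\ref{question}.

\begin{corollary}
A pair $(n,m)$ with $1\le m\le n-1$ has the property in Question~\ref{question} if and only if $n\le7$ or $m\in\{1,2,n-2,n-1\}$.
\end{corollary}

The splitting statement was proved by Chu--Kwong--Lee \cite{CKL} for $n\le5$, and Xu \cite{Xu} extended it to $n=6$. Generic regularity of minimizing hypersurfaces is known up to dimension $11$ \cite{CMSW}. It can carry a nonexistence argument a few dimensions past $7$, but no further. To our knowledge, neither assertion of Theorem~\ref{A} was known for general $n$.

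For scalar curvature, singularities have recently been overcome by conformal blow-up, in the work of Bi--Hao--He--Shi--Zhu \cite{BHHSZ}, Brendle--Wang \cite{BW}, Bi--Zhu \cite{BZ} and Wang--Wang--Xie--Zhu \cite{WWXZ}. Our starting point is the form of this method used by Wang--Wang--Xie \cite{WWX} to prove Schoen's conjecture on $L^\infty$-metrics for tori. They insert a Green-type function of the singular set into both the metric and the weight of a weighted scalar curvature. This produces a large gain of curvature near the singular set, which pays for altering a comparison map there \cite[Sections 4 and 5]{WWX}.

A conformal change $g\mapsto e^{2\phi}g$ is poorly suited to
\[
 2C_{n-2}(e_1,\dots,e_{n-2})=R-2\sec(e_{n-1},e_n).
\]
It introduces the trace of $\nabla^2\phi$ over a $2$-plane, and a weight does not cancel this term. The new point of this paper is that the metric can be left alone. We work with the quantity
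\[
 R-2\max\sec+2\Delta f-|\nabla f|^2+\sum_{i=1}^{n-2}\bigl(h_i^2-2|\nabla h_i|\bigr),
\]
where $f$ is a weight and $h=(h_1,\dots,h_{n-2})$ is a proper map to $\R^{n-2}$. Its positivity passes to a $\mu$-bubble of $h_1$. By general position, the remaining functions have no common zero on the singular set of the bubble. We put a Green-type function into the weight only, and spend the gain on making one of the remaining functions infinite near each singular point. The later slices then stay in the regular part.

Several ingredients come from earlier work. Slicing by successive $\mu$-bubbles is Gromov's approach to the cube inequality \cite{Gromov}. Hiding a region behind an infinite potential is the shielding principle of Lesourd--Unger--Yau \cite{LUY}. Building the Green-type function from a Hausdorff covering follows \cite{BHHSZ,WWX}, and obtaining it by restriction from the ambient space follows \cite{BW}.

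The argument is local, so it also applies to open manifolds. A closed connected oriented Riemannian manifold $B^k$ is called \emph{enlargeable} if, for every $\eps>0$, some covering of $B$ has a smooth $\eps$-Lipschitz map to $\sph^k$ of nonzero degree that is constant outside a compact set. No spin condition is imposed. Tori and nonpositively curved manifolds are enlargeable \cite{GL83}.

\begin{theorem}\label{B}
Let $n\ge4$, let $B^{n-2}$ be enlargeable, let $M^2$ be a closed connected oriented surface, and let $X^n$ be any connected oriented manifold without boundary. Then $(M\times B)\#X$ admits no complete metric with $C_{n-2}>0$.
\end{theorem}

For $B=\tor^{n-2}$ and $n\le7$ this is a theorem of Chen \cite{Chen}. We also obtain an analogue of Gromov's cube inequality.

\begin{theorem}\label{C}
Let $n\ge3$, let $M^2$ be a closed connected oriented surface, and let $g$ be a metric on $M\times[-1,1]^{n-2}$ with $2C_{n-2}\ge\sigma>0$. The distances $d_1,\dots,d_{n-2}$ between opposite faces satisfy
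\[
 \sum_{i=1}^{n-2}\frac{4\pi^2}{d_i^2}\ge\sigma,
\]
and the constant $4\pi^2$ is optimal.
\end{theorem}

For rigidity in the case $m=n-2$, we apply the weighted inequality to harmonic functions on an abelian cover. This forces the corresponding harmonic $1$-forms to have constant length, and then to be parallel. The case $m=2$ needs only one hypersurface and no blow-up. There we justify the Bochner formula across the singular set by an $L^4$ estimate.

Section~\ref{sec:weighted} states the weighted inequality and contains the curvature computation on a $\mu$-bubble. Section~\ref{sec:blowup} constructs the blow-up. Section~\ref{sec:extremality} proves the weighted inequality and Theorems~\ref{B} and~\ref{C}, and Section~\ref{sec:rigidity} proves Theorem~\ref{A}. The existence of the $\mu$-bubbles is proved in the appendix.

\section{Weighted intermediate curvature}\label{sec:weighted}

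In this section we formulate the inequality on which the case $m=n-2$ rests, and we carry out the smooth part of its inductive proof. Unless stated otherwise, manifolds have no boundary and need not be complete or connected. We write $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$. A hypersurface with unit normal $\nu$ has second fundamental form $A=\nabla\nu$ and mean curvature $H=\tr A$.

\begin{definition}
Let $(N^n,g)$ be a Riemannian manifold with $n\ge2$. Let $K(g)$ be the largest sectional curvature at each point. For $f\in C^\infty(N)$ we set
\[
 \Lambda(g)=R(g)-2K(g),\qquad \Lambda_f(g)=\Lambda(g)+2\Delta f-|\nabla f|^2 .
\]
\end{definition}

The function $\Lambda(g)$ is continuous. It vanishes if $n=2$, and it is the pointwise minimum of $2C_{n-2}$ if $n\ge3$.

\begin{definition}
A \emph{potential} on $N$ is a continuous function $h\colon N\to[-\infty,\infty]$ that is smooth where it is finite and satisfies there
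\begin{equation}\label{eq:tame}
 |\nabla h|\le C(1+|h|)^{3/2},
\end{equation}
with $C$ uniform on each compact subset of $N$. For a tuple $h=(h_1,\dots,h_k)$ of potentials, we put
\[
 \D(h)=\{x\in N: |h_i(x)|<\infty\text{ for all }i\},\qquad
 P_g(h)=\sum_{i=1}^k\bigl(h_i^2-2|\nabla h_i|\bigr).
\]
If $N$ is oriented, the tuple is called \emph{essential} if $k=n-2$, the set $\D(h)$ is relatively compact in $N$, and some closed $2$-form on $N$ has nonzero integral over a regular fiber of $h\colon\D(h)\to\R^{n-2}$.
\end{definition}

When $\D(h)$ is relatively compact, the map $h\colon\D(h)\to\R^k$ is proper. Its regular fibers are therefore compact and homologous to one another. For $n=2$, the empty tuple can be essential only if $N$ is closed and nonempty. A basic example of a potential is $\zeta_L\circ w$, where $w$ is smooth, $L>0$, and
\begin{equation}\label{eq:zeta}
 \zeta_L(s)=\frac{s}{(1-s^2/L^2)^2}\ \text{ for }|s|<L,\qquad
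 \zeta_L(s)=\pm\infty\ \text{ for }\pm s\ge L.
\end{equation}

The following inequality is the main technical result of the paper.

\begin{theorem}\label{thm:weighted}
Let $(N^n,g)$ be an oriented Riemannian manifold with $n\ge2$, let $f\in C^\infty(N)$, and let $h$ be an essential tuple of potentials. Then
\[
 \inf_{\D(h)}\bigl(\Lambda_f(g)+P_g(h)\bigr)\le0 .
\]
\end{theorem}

\subsection{Weighted $\mu$-bubbles}
We use the following form of the existence theory. Its proof is given in the appendix.

\begin{proposition}\label{prop:bubble}
Let $h$ be a single potential on $(N^n,g)$, let $f\in C^\infty(N)$, and let $U\Subset N$ be open. There are $T>0$ and an open set $\Omega\subset U$ with the following properties.
\begin{enumerate}
\item $U\cap\{h\ge T\}\subset\Omega\subset\{h>-T\}$, and $|h|<T$ on $U\cap\partial\Omega$.
\item $U\cap\partial\Omega=\Sigma\sqcup\Sing$, where $\Sigma$ is a smooth embedded hypersurface with $\Omega$ on one side. The set $\Sing$ is closed in $U$, has Hausdorff dimension at most $n-8$, and is empty if $n\le7$.
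\item With $\nu$ the outer normal, $H=h+\partial_\nu f$ on $\Sigma$. Moreover, there is a positive function $\varphi\in C^\infty(\Sigma)$ with
\begin{equation}\label{eq:stable}
 -\varphi^{-1}\Delta^\Sigma_f\varphi\ge|A|^2+\Ric(\nu,\nu)+\nabla^2f(\nu,\nu)+\partial_\nu h .
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{The curvature of a bubble}
The next computation is of the type used in \cite{SY79,BHJ}. What matters for us is that it leaves room for an arbitrary second factor $u$ in the weight.

\begin{lemma}\label{lem:descent}
In the setting of Proposition~\ref{prop:bubble}, let $n\ge3$ and let $u\in C^\infty(\Sigma)$ be positive. Put $\tilde f=f-\log(\varphi u)$. Then the induced metric $g_\Sigma$ satisfies
\[
 \Lambda_{\tilde f}(g_\Sigma)\ge\Lambda_f(g)+h^2-2|\nabla h|-2u^{-1}\Delta_f^\Sigma u .
\]
\end{lemma}

\begin{proof}
For orthonormal vectors $e_1,e_2$ tangent to $\Sigma$, we have $2(A_{11}A_{22}-A_{12}^2)\le|A|^2$. The Gauss equation thus gives $2K(g_\Sigma)\le2K(g)+|A|^2$, and hence
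\[
 \Lambda(g_\Sigma)\ge\Lambda(g)-2\Ric(\nu,\nu)+H^2-2|A|^2 .
\]
For the restriction of the weight,
\[
 2\Delta^\Sigma f-|\nabla^\Sigma f|^2=2\Delta f-|\nabla f|^2-2\nabla^2f(\nu,\nu)-2H\partial_\nu f+(\partial_\nu f)^2 .
\]
Expanding the definition of $\tilde f$ gives
\[
 2\Delta^\Sigma\tilde f-|\nabla^\Sigma\tilde f|^2
 =2\Delta^\Sigma f-|\nabla^\Sigma f|^2-\frac{2\Delta_f^\Sigma\varphi}{\varphi}-\frac{2\Delta_f^\Sigma u}{u}
 +\Bigl|\nabla^\Sigma\log\frac{\varphi}{u}\Bigr|^2 .
\]
Add these three relations and apply \eqref{eq:stable}. The result is
\[
 \Lambda_{\tilde f}(g_\Sigma)\ge\Lambda_f(g)+(H-\partial_\nu f)^2+2\partial_\nu h-2u^{-1}\Delta_f^\Sigma u .
\]
Since $H-\partial_\nu f=h$, the lemma follows.
\end{proof}

\section{Blow-up of the singular set}\label{sec:blowup}

In this section we use the term $-2u^{-1}\Delta_f^\Sigma u$ of Lemma~\ref{lem:descent} to remove a small compact set from the domain of a tuple of potentials. Throughout, we fix
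\begin{itemize}
\item a Riemannian manifold $(N^n,g)$ with $n\ge7$, and a function $f\in C^\infty(N)$;
\item a smooth hypersurface $\Sigma\subset N$, not necessarily closed, that is relatively compact and has bounded mean curvature;
\item a compact set $\Sing\subset N$ with $\mathcal H^{n-6}(\Sing)=0$.
\end{itemize}
We first construct one potential that is infinite near $\Sing$.

\begin{proposition}\label{prop:blowup}
For every neighborhood $V$ of $\Sing$ and every $\eps>0$, there are a positive function $u\in C^\infty(N)$ and a potential $\eta\ge0$ on $N$ such that
\begin{enumerate}
\item $\eta$ has compact support in $V$, and $\eta=\infty$ on a neighborhood of $\Sing$;
\item on $\Sigma\cap\{\eta<\infty\}$ we have
\[
 -2u^{-1}\Delta_f^\Sigma u+\eta^2-2|\nabla^\Sigma\eta|\ge-\eps .
\]
\end{enumerate}
\end{proposition}

Repeated use of this construction gives the statement needed for the induction.

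\begin{proposition}\label{prop:shield}
Let $h=(h_1,\dots,h_k)$ be a tuple of potentials on $N$ with $h^{-1}(0)\cap\Sing=\emptyset$, and let $\eps>0$. There are a positive function $u\in C^\infty(N)$ and a tuple $\tilde h$ of $k$ potentials on $N$ such that
\begin{enumerate}
\item $|\tilde h_i|\ge|h_i|$ for all $i$, and $\tilde h=h$ near $h^{-1}(0)$;
\item the closure of $\D(\tilde h)$ is disjoint from $\Sing$;
\item on $\Sigma\cap\D(\tilde h)$ we have
\[
 -2u^{-1}\Delta_f^\Sigma u+P_{g_\Sigma}(\tilde h|_\Sigma)\ge P_g(h)-\eps .
\]
\end{enumerate}
\end{proposition}

\subsection{Blow-up of one potential}

\begin{proof}[Proof of Proposition~\ref{prop:blowup}]
By Nash's theorem, we may regard $N$ as an isometrically embedded submanifold of a Euclidean space. The Euclidean mean curvature vector of $\Sigma$ is bounded. Put $p=n-6$ and $q=n-4$.

\medskip
\noindent\emph{Step 1: An almost superharmonic kernel.}
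For $x_0\in\Sing$ and $0<r\le1$, let $s(x)=|x-x_0|^2+r^2$. Then $|\nabla s|^2\le4s$. On $\Sigma$ we also have $\Delta_f^\Sigma s\ge2(n-1)-2C_1\sqrt s$, with $C_1$ independent of $x_0$ and $r$. Since $n-1-(q+2)=1$, it follows that
\begin{equation}\label{eq:kernel}
 \Delta_f^\Sigma s^{-q/2}\le-q\,s^{-q/2-1}\bigl(1-C_1\sqrt s\bigr)\le C_2 .
\end{equation}
For the last inequality, note that the middle expression is nonpositive unless $\sqrt s>1/C_1$. The constant $C_2$ is again independent of $x_0$ and $r$.

\medskip
\noindent\emph{Step 2: The Green-type function.}
Choose an open set $V_0\supset\Sing$ and $\chi\in C_c^\infty(V)$ with $0\le\chi\le1$ and $\chi=1$ on $V_0$. Fix $b>0$ so small that $8b|\nabla\chi|\le\eps$, and set $a=(8p/b)^2$.

Let $\delta\in(0,1)$, to be chosen last. Cover $\Sing$ by finitely many open Euclidean balls with centers $x_j\in\Sing$ and radii $r_j$ such that $\sum_jr_j^p\le\delta$. With $s_j=|x-x_j|^2+r_j^2$, define smooth functions on $N$ by
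\[
 \theta_j=\Bigl(\frac{2r_j^2}{s_j}\Bigr)^{p/2},\qquad
 \Theta=\sum_j\theta_j,\qquad
 \Psi=a\sum_j\frac{\theta_j}{s_j},\qquad
 u=\sqrt{1+\Psi}.
\]
Then $\Theta>1$ on each of the balls. As $\delta\to0$, both $\Theta$ and $\Psi$ tend to zero in $C^1$ on the compact set $\supp\chi\setminus V_0$.

Since $q=p+2$, inequality \eqref{eq:kernel} gives $\Delta_f^\Sigma\Psi\le2^{p/2}aC_2\delta$. For small $\delta$, we obtain on all of $\Sigma$
\begin{equation}\label{eq:gain}
 -\frac{2\Delta_f^\Sigma u}{u}=2|\nabla^\Sigma\log u|^2-\frac{\Delta_f^\Sigma\Psi}{u^2}
 \ge2|\nabla^\Sigma\log u|^2-\frac\eps2 .
\end{equation}
Also, $|\nabla\theta_j|\le p\,\theta_js_j^{-1/2}$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:theta}
 |\nabla\Theta|\le p\sqrt{\Theta\Psi/a}\le\frac{bu}{8}\qquad\text{wherever }\Theta\le1 .
\end{equation}

\medskip
\noindent\emph{Step 3: The potential.}
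Take $\delta$ so small that $\Theta<1/2$ on $\supp\chi\setminus V_0$. Define
\[
 \eta=\frac{b\chi u}{(1-\Theta)^2}\quad\text{on }\{\Theta<1\},
\]
and put $\eta=\infty$ on $V_0\cap\{\Theta\ge1\}$ and $\eta=0$ at all remaining points. This function is continuous and satisfies (1). On $V_0\cap\{\Theta<1\}$ we have $\eta\ge b(1-\Theta)^{-2}$ and $|\nabla\eta|\le C(1-\Theta)^{-3}$. Hence $\eta$ is a potential.

On $\supp\chi\setminus V_0$, the function $\eta$ converges to $b\chi$ in $C^1$ as $\delta\to0$. For small $\delta$ we thus have $2|\nabla\eta|\le\eps/2$ outside $V_0$. There, (2) follows from \eqref{eq:gain}.

On $\Sigma\cap V_0\cap\{\Theta<1\}$, inequality \eqref{eq:theta} gives
\[
 |\nabla^\Sigma\eta|\le\eta|\nabla^\Sigma\log u|+\frac{b^2u^2}{4(1-\Theta)^3}
 \le\eta|\nabla^\Sigma\log u|+\frac{\eta^2}{4}.
\]
Consequently,
\[
 \eta^2-2|\nabla^\Sigma\eta|\ge\tfrac12\eta^2-2\eta|\nabla^\Sigma\log u|\ge-2|\nabla^\Sigma\log u|^2 .
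\]
Adding \eqref{eq:gain} proves (2) in this region as well.
\end{proof}

\subsection{Blow-up of a tuple of potentials}
Different parts of $\Sing$ must be handled by different components of $h$. Dividing the gain \eqref{eq:gain} among them would not suffice when $k$ is large. Instead, we absorb each factor $u$ into the weight before constructing the next one. The full gain is then available every time.

\begin{proof}[Proof of Proposition~\ref{prop:shield}]
The open sets $\{\pm h_i>0\}$ cover $\Sing$. We can therefore write $\Sing=\Sing_1\cup\dots\cup\Sing_L$ with compact sets
\[
 \Sing_l\subset V_l:=\{\sigma_lh_{i_l}>0\},\qquad\sigma_l\in\{1,-1\}.
\]
Put $f_0=f$. For $l=1,\dots,L$ in turn, apply Proposition~\ref{prop:blowup} to $\Sing_l$ and $V_l$, with weight $f_{l-1}$ and error $\eps/L$. This gives $u_l$ and $\eta_l$. Then set $f_l=f_{l-1}-2\log u_l$, which is again smooth on $N$.

Define
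\[
 u=u_1\cdots u_L,\qquad \tilde h_i=h_i+\sum_{l:\,i_l=i}\sigma_l\eta_l .
\]
At any point, the nonzero summands in $\tilde h_i$ have the same sign. Hence $\tilde h_i$ is a potential and $|\tilde h_i|\ge|h_i|$. The supports of the $\eta_l$ are compact and avoid $h^{-1}(0)$, which proves (1). Near each point of $\Sing$, some $\tilde h_i$ is infinite, which proves (2).

The agreement of signs also gives, on $\Sigma\cap\D(\tilde h)$,
\[
 P_{g_\Sigma}(\tilde h|_\Sigma)\ge P_g(h)+\sum_{l=1}^L\bigl(\eta_l^2-2|\nabla^\Sigma\eta_l|\bigr).
\]
By the product rule,
\[
 u^{-1}\Delta_f^\Sigma u=\sum_{l=1}^Lu_l^{-1}\Delta^\Sigma_{f_{l-1}}u_l .
\]
Summing the $L$ inequalities from Proposition~\ref{prop:blowup}(2) now proves (3).
\end{proof}

\section{Proofs of the extremality results}\label{sec:extremality}

We first prove Theorem~\ref{thm:weighted} by induction on the dimension. Theorems~\ref{B} and~\ref{C} then follow from suitable choices of potentials.

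\subsection{The weighted inequality}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
If $n=2$, then $N$ is closed and $\Lambda(g)=0$. At a maximum point of $f$ we get $\Lambda_f(g)\le0$.

Let $n\ge3$, and assume the theorem in dimension $n-1$. Write $\D=\D(h)$ and $h'=(h_2,\dots,h_{n-2})$. Let $\omega$ be a closed $2$-form with nonzero integral over the regular fibers of $h$. Suppose, for a contradiction, that
\begin{equation}\label{eq:contra}
 \Lambda_f(g)+P_g(h)\ge3\kappa>0\qquad\text{on }\D .
\end{equation}

\medskip
\noindent\emph{Step 1: The bubble.}
Choose an open set $U$ with $\overline\D\subset U\Subset N$. Apply Proposition~\ref{prop:bubble} to $h_1$ to obtain $T$, $\Omega$, $\Sigma$, $\Sing$ and $\varphi$. Since $|h_1|<T$ on $\Sigma\cup\Sing$, the hypersurface $\Sigma$ has bounded mean curvature, and
\begin{equation}\label{eq:inD}
 (\Sigma\cup\Sing)\cap\D(h')\subset\D .
\end{equation}

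\medskip
\noindent\emph{Step 2: General position.}
The map $h'\colon\D\to\R^{n-3}$ is locally Lipschitz, so $h'(\Sing\cap\D)$ has measure zero. By Sard's theorem, almost every $a\in\R^{n-3}$ lies outside this set and is a regular value of both $h'|_\D$ and $h'|_{\Sigma\cap\D}$. (If $n=3$, then $\Sing$ is empty and there is nothing to choose.)

By \eqref{eq:tame}, the left side of \eqref{eq:contra} is also at least $\frac12|h|^2-C$ on $\D$. So if we take such an $a$ small enough and replace $h'$ by $h'-a$, then \eqref{eq:contra} still holds with $2\kappa$ in place of $3\kappa$. We make this replacement. By \eqref{eq:inD}, $h'$ now has no zero on $\Sing$.

The set $W=\D\cap\{h'=0\}$ is an oriented $3$-manifold on which $h_1$ is proper. It avoids $\Sing$ and is transverse to $\Sigma$. Let $c>T$ be a regular value of $h_1|_W$. By Proposition~\ref{prop:bubble}(1), the set $\overline\Omega\cap W\cap\{h_1\le c\}$ is a compact domain in $W$. Its boundary consists of $\Sigma\cap W$ and $W\cap\{h_1=c\}$. Stokes' theorem gives
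\begin{equation}\label{eq:homology}
 \int_{\Sigma\cap\{h'=0\}}\omega=\pm\int_{h^{-1}(c,0)}\omega\ne0 .
\end{equation}

\medskip
\noindent\emph{Step 3: Removing the singular set.}
If $n\le7$, put $u=1$ and $\tilde h=h'$. Otherwise, apply Proposition~\ref{prop:shield} to $h'$ and the compact set $\Sing\cap\overline\D$, with $\eps=\kappa$, to obtain $u$ and $\tilde h$.

By \eqref{eq:inD}, the closure of $\Sigma\cap\D(\tilde h)$ in $N$ is contained in $\overline\D\cap(\Sigma\cup\Sing)$. It does not meet $\Sing$, so it is a compact subset of $\Sigma$. The tuples $\tilde h$ and $h'$ have the same zero set and agree near it. In view of \eqref{eq:homology}, $\tilde h|_\Sigma$ is an essential tuple on the smooth oriented $(n-1)$-manifold $\Sigma$.

Let $\tilde f=f-\log(\varphi u)$. By Lemma~\ref{lem:descent} and Proposition~\ref{prop:shield}(3), on $\Sigma\cap\D(\tilde h)$ we have
\[
 \Lambda_{\tilde f}(g_\Sigma)+P_{g_\Sigma}(\tilde h|_\Sigma)
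 \ge\Lambda_f(g)+h_1^2-2|\nabla h_1|+P_g(h')-\kappa\ge\kappa .
\]
This contradicts the induction hypothesis.
\end{proof}

\subsection{Manifolds with arbitrary ends}

\begin{proof}[Proof of Theorem~\ref{B}]
Suppose that $g$ is a complete metric on $N=(M\times B)\#X$ with $\Lambda(g)>0$, and put $k=n-2$. Collapse the $X$ summand and project to $B$. This gives a smooth map $\Phi\colon N\to B$ that equals a constant $b_0$ outside a compact set $Z$.

Let $\omega$ be the pullback to $N$ of an area form on $M$ of total area one. The map $\Phi$ is proper over $B\setminus\{b_0\}$, which is connected. So $\omega$ has integral one over every regular fiber other than $\Phi^{-1}(b_0)$.

Given $\eps>0$, take a covering $\widetilde B$ and an $\eps$-Lipschitz map $\widetilde B\to\sph^k$ as in the definition of enlargeability. Compose it with stereographic projection from its value at infinity, or from any point if $\widetilde B$ is compact. We obtain a proper map $z$ of nonzero degree from an open subset of $\widetilde B$ to $\R^k$. It satisfies $|dz|\le C\eps$ wherever $\max_i|z_i|<3$. Here and below, $C$ is independent of $\eps$.

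Let $\widehat N\to N$ be the pullback covering, with lifted map $\widehat\Phi\colon\widehat N\to\widetilde B$. Let $N'$ be the preimage of $\{\max_i|z_i|<3\}$ under $\widehat\Phi$. For a small generic $a\in\R^k$, put $w=z\circ\widehat\Phi-a$ on $N'$. Then $0$ is a regular value of $w$, the fiber $w^{-1}(0)$ lies over $Z$, and
\[
 \int_{w^{-1}(0)}\omega=\pm\deg z\ne0 .
\]
Over $N\setminus Z$, the function $w_1$ is locally constant and takes finitely many values. By genericity, none of them is zero.

Let $h_i^0=\sqrt\eps\,\zeta_1(w_i)$. Since $\zeta_1'\le C(1+\zeta_1^2)$, for small $\eps$ we have
\[
 (h_i^0)^2-2|\nabla h_i^0|\ge\eps\zeta_1^2-C\eps^{3/2}(1+\zeta_1^2)\ge-C\eps^{3/2}.
\]
Fix $\eps$ so small that $\Lambda(g)+P_g(h^0)\ge\frac12\min_Z\Lambda(g)$ over $Z$. Over $N\setminus Z$, all $h_i^0$ are locally constant, and $|h_1^0|\ge c$ for some $c>0$.

By completeness, there is a smooth proper function $t\colon N\to[0,\infty)$ with $|\nabla t|\le1$ that vanishes near $Z$. Put $\delta=c/4$ and $h_i=h_i^0$ for $i\ge2$. Define
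\[
 h_1=h_1^0\,(1-\delta t)^{-2}\qquad\text{where }\delta t<1,
\]
and let $h_1$ be infinite, with the sign of $h_1^0$, where $\delta t\ge1$. Over $N\setminus Z$, wherever $h_1$ is finite,
\[
 2|\nabla h_1|\le4\delta|h_1^0|(1-\delta t)^{-3}\le h_1^2 .
\]
Thus $P_g(h)\ge0$ over $N\setminus Z$.

The set $\D(h)$ is contained in the compact subset $\{\delta t\le1,\ \max_i|w_i|\le1\}$ of $N'$. So $h$ is essential, and $\Lambda(g)+P_g(h)$ has a positive lower bound on $\D(h)$. This contradicts Theorem~\ref{thm:weighted}.
\end{proof}

\subsection{The width inequality}

\begin{proof}[Proof of Theorem~\ref{C}]
Fix numbers $c_i>2\pi/d_i$. For $\delta>0$, define $G_i$ by
\[
 \frac1{G_i(t)}=\frac{2}{c_i^2+t^2}+\frac{\delta}{(1+t^2)^{3/4}} .
\]
Let $\beta_i$ be the solution of $\beta_i'=G_i(\beta_i)$ with $\beta_i(0)=0$. It is odd and becomes infinite at $\pm\ell_i/2$, where
\[
 \ell_i=\int_\R\frac{dt}{G_i(t)}=\frac{2\pi}{c_i}+O(\delta).
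\]
Choose $\delta$ so that $\ell_i<d_i$, and extend $\beta_i$ by $\pm\infty$. Then $\beta_i$ is a potential on $\R$, and $\beta_i^2-2\beta_i'\ge-c_i^2$.

By smoothing a distance function, we find $w_i$ with $|\nabla w_i|\le1$ such that $\pm w_i>\ell_i/2$ on the face $\{x_i=\pm1\}$. The potentials $h_i=\beta_i(w_i)$ have relatively compact domain in the interior of $M\times[-1,1]^{n-2}$. The linear homotopy from $w$ to the projection onto the cube has no zeros on the boundary. Hence the regular fibers of $h$ are homologous to $M$, and $h$ is essential.

Theorem~\ref{thm:weighted} with $f=0$ gives $\sigma\le\sum_ic_i^2$. Letting $c_i\to2\pi/d_i$ proves the inequality.

For optimality, consider $\sph^3\times\R^{n-3}$, on which $\Lambda=6-2=4$. Remove two small antipodal caps from $\sph^3$ and take the product with a large cube. Then $d_1$ is arbitrarily close to $\pi$, and the other $d_i$ are arbitrarily large.
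\end{proof}

\section{Rigidity results}\label{sec:rigidity}

In this section we prove Theorem~\ref{A}. Throughout, $(N^n,g)$ and $\alpha_1,\dots,\alpha_m$ are as in that theorem, and $C_m\ge0$. Let $\mathcal E$ be the $m$-dimensional space spanned by the harmonic representatives of the $\alpha_i$. By Poincar\'e duality, there is a closed $(n-m)$-form $\omega$ with
\begin{equation}\label{eq:cup}
 \langle\alpha_1\cup\dots\cup\alpha_m\cup[\omega],[N]\rangle\ne0 .
\end{equation}
It suffices to show that $\Ric_g\ge0$. Indeed, the forms in $\mathcal E$ are then parallel by Bochner's theorem. They split off a factor $\R^m$ of the universal cover, and $C_m$ vanishes on an orthonormal basis of this factor.

\subsection{The case $m=n-2$}
A bar denotes the average over $N$. We give $\mathcal E$ the inner product $\overline{\langle\xi,\xi'\rangle}$.

\begin{lemma}\label{lem:length}
Every unit element of $\mathcal E$ has pointwise length one.
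\end{lemma}

\begin{proof}
Suppose that some unit element $\xi_1$ does not. Then $\overline{|\xi_1|}<1$ by the Cauchy--Schwarz inequality. Complete $\xi_1$ to an orthonormal basis $\xi_1,\dots,\xi_m$ of $\mathcal E$. Since $\overline{|\xi_i|}\le1$ for every $i$, there is a smooth function $\rho$ with
\[
 \rho\ge\sum_i|\xi_i|,\qquad\bar\rho<m .
\]
We use this gap to contradict Theorem~\ref{thm:weighted}.

The classes $\alpha_i$ define a harmonic map $N\to\tor^m$. Let $\widehat N$ be the pullback of the covering $\R^m\to\tor^m$. On $\widehat N$ we can write $\xi_i=dw_i$ with $w_i$ harmonic. The map $w\colon\widehat N\to\R^m$ is proper. By \eqref{eq:cup}, $\omega$ has nonzero integral over its regular fibers.

Solve on $N$ the equations
\[
 \Delta\phi_{ij}=\langle\xi_i,\xi_j\rangle-\delta_{ij},\qquad
 \Delta\phi=\rho-\bar\rho-\sum_i(|\xi_i|^2-1).
\]
This is possible because the right sides have mean zero. For $\tau>0$ and large $L$, put $y=\sqrt\tau\,w$ and define on $\widehat N$
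\[
 f=\frac{|y|^2}{2}+\tau\phi+\frac\tau2\sum_{i,j}y_iy_j\phi_{ij},\qquad
 h_i=\sqrt\tau\,\zeta_L(y_i).
\]
The tuple $h$ is essential, with $\D(h)=\{\max_i|y_i|<L\}$. On this set, as $\tau\to0$,
\begin{align*}
 \Delta f&=\tau(m+\rho-\bar\rho)+\frac\tau2\Bigl(\Bigl|\sum_iy_i\xi_i\Bigr|^2-|y|^2\Bigr)+O_L(\tau^{3/2}),\\
 |\nabla f|^2&=\tau\Bigl|\sum_iy_i\xi_i\Bigr|^2+O_L(\tau^{3/2}).
\end{align*}
Since $\Lambda(g)\ge0$, we obtain
\begin{equation}\label{eq:hom1}
 \Lambda_f(g)\ge\tau\bigl(2(m-\bar\rho)+2\rho-|y|^2\bigr)-O_L(\tau^{3/2}).
\end{equation}

To estimate $P_g(h)$, let $G(s)=(1-s^2/L^2)^{-4}-1$ and $c=\max_i\max_N|\xi_i|$. From \eqref{eq:zeta} we have $\zeta_L^2=s^2(1+G)$ and $\zeta_L'\le1+5G$. Hence
\[
 \zeta_L(y_i)^2-2\zeta_L'(y_i)|\xi_i|\ge y_i^2-2|\xi_i|+(y_i^2-10c)\,G(y_i).
\]
The last term is nonnegative if $y_i^2\ge10c$, and it is $O(L^{-2})$ otherwise. Therefore
\begin{equation}\label{eq:hom2}
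 P_g(h)\ge\tau\bigl(|y|^2-2\rho-CL^{-2}\bigr),
\end{equation}
with $C$ independent of $L$ and $\tau$.

Choose $L$ so that $CL^{-2}\le m-\bar\rho$, and then take $\tau$ small. The sum of \eqref{eq:hom1} and \eqref{eq:hom2} is bounded below by a positive constant on $\D(h)$. This contradicts Theorem~\ref{thm:weighted}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A} for $m=n-2$]
By Lemma~\ref{lem:length} and polarization, an orthonormal basis $\xi_1,\dots,\xi_m$ of $\mathcal E$ is orthonormal at every point. Let $e_i$ be the dual vector fields, and let $\Pi$ be the field of $2$-planes orthogonal to them. The tensors $S_i=\nabla\xi_i$ are symmetric, and
\[
 S_i(e_j,\cdot)+S_j(e_i,\cdot)=d\langle\xi_i,\xi_j\rangle=0 .
\]
Thus $S_i(e_j,e_l)$ is skew in $i,j$ and symmetric in $j,l$, so it vanishes. Put $a_{ij}=S_i(e_j,\cdot)|_\Pi$. Then $a_{ij}=-a_{ji}$ and $|[e_i,e_j]|=2|a_{ij}|$.

The Bochner formula gives
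\[
 \Ric(e_i,e_i)=-|S_i|^2=-\bigl|S_i|_\Pi\bigr|^2-2\sum_j|a_{ij}|^2 .
\]
Local primitives of the $\xi_i$ define a Riemannian submersion to $\R^m$. O'Neill's formula therefore gives $\sec(e_i,e_j)=-3|a_{ij}|^2$. It follows that
\[
 0\le C_m(e_1,\dots,e_m)=\sum_i\Ric(e_i,e_i)-\sum_{i<j}\sec(e_i,e_j)
 =-\sum_i\bigl|S_i|_\Pi\bigr|^2-\sum_{i<j}|a_{ij}|^2 .
\]
So every $\xi_i$ is parallel, and the universal cover is a product $X^2\times\R^{n-2}$. Evaluating $R-2\sec\ge0$ on a plane that meets both factors shows that $R\ge0$. Hence $X$ has nonnegative Gauss curvature, and $\Ric_g\ge0$.
\end{proof}

\subsection{The case $m=2$}
We begin with a localized form of the Bochner argument on stable hypersurfaces; compare \cite{Tanno}. We identify $1$-forms with vector fields.

\begin{lemma}\label{lem:bochner}
Let $\Sigma$ be a two-sided immersed hypersurface in $N$, and let $V\in C^\infty(\Sigma)$. Suppose that
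\begin{equation}\label{eq:stab2}
 \int_\Sigma|\nabla\psi|^2\ge\int_\Sigma\bigl(|A|^2+\Ric(\nu,\nu)+V\bigr)\psi^2
\end{equation}
for all compactly supported Lipschitz functions $\psi$. Then for every such $\psi$ and every smooth closed $1$-form $\xi$ on $\Sigma$,
\begin{multline}\label{eq:bochner}
 \int_\Sigma\psi^2\Bigl(\frac{|\nabla\xi|^2+|A|^2|\xi|^2}{2(n-1)}+V|\xi|^2\Bigr)\\
 \le C_n\int_\Sigma\Bigl(\psi^2(\dv\xi)^2+\bigl(|\nabla\psi|^2+H^2\psi^2\bigr)|\xi|^2\Bigr).
\end{multline}
\end{lemma}

\begin{proof}
Let $S$ be a symmetric endomorphism of $\R^d$, where $d=n-1$, and let $e$ be a unit vector. Splitting off the trace gives $|Se|\le\sqrt{1-1/d}\,|S|+|\tr S|$. Hence
\begin{equation}\label{eq:alg}
 |Se|^2+|\tr S|\,|Se|\le\Bigl(1-\frac1{2d}\Bigr)|S|^2+C_n(\tr S)^2 .
\end{equation}
Since $\xi$ is closed,
\[
 \dv\bigl(\nabla_\xi\xi-(\dv\xi)\xi\bigr)=|\nabla\xi|^2+\Ric_\Sigma(\xi,\xi)-(\dv\xi)^2 .
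\]
Multiply this identity by $\psi^2$, integrate by parts, and add \eqref{eq:stab2} for the test function $\psi|\xi|$. The terms containing $\nabla\xi(\nabla\psi,\xi)$ cancel, and we obtain
\begin{multline*}
 \int_\Sigma\psi^2\Bigl(|\nabla\xi|^2-\bigl|\nabla|\xi|\bigr|^2+\Ric_\Sigma(\xi,\xi)+\bigl(|A|^2+\Ric(\nu,\nu)+V\bigr)|\xi|^2\Bigr)\\
 \le2\int_\Sigma\bigl(\psi^2(\dv\xi)^2+|\nabla\psi|^2|\xi|^2\bigr).
\end{multline*}
For a unit tangent vector $e$, the Gauss equation reads
\begin{equation}\label{eq:gauss}
 \Ric_\Sigma(e,e)+\Ric(\nu,\nu)=C_2(\nu,e)+HA(e,e)-|Ae|^2 .
\end{equation}
Take $e=\xi/|\xi|$ where $\xi\ne0$. The lemma follows from $C_2\ge0$ and from \eqref{eq:alg}, applied to $S=A$ and to $S=\nabla\xi$.
\end{proof}

Let $\beta$ be a smooth closed form on $N$ representing $\alpha_2$.

\begin{proposition}\label{prop:smooth}
There is a smooth closed connected oriented hypersurface $\Sigma\subset N$ that minimizes area in its homology class and satisfies $\int_\Sigma\beta\wedge\omega\ne0$.
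\end{proposition}

\begin{proof}
We use the standard theory of codimension-one minimizers \cite[\S37]{Simon}. The class dual to $\alpha_1$ contains a mass-minimizing integral cycle, whose singular set has dimension at most $n-8$. Each oriented component of its regular part is itself a cycle that minimizes mass in its homology class. By \eqref{eq:cup}, one of these components $\Sigma$ satisfies $\int_\Sigma\beta\wedge\omega\ne0$. It is minimal and satisfies \eqref{eq:stab2} with $V=0$. We must show that $\Sing=\overline\Sigma\setminus\Sigma$ is removable.

\medskip
\noindent\emph{Step 1: Cutoff functions.}
The monotonicity formula gives $\mathcal H^{n-1}(\Sigma\cap B_r)\le Cr^{n-1}$. If $\Sing\ne\emptyset$, cover it by finitely many balls $B(x_j,r_j)$ with $\sum_jr_j^{n-5}$ small. Take the minimum of the linear cutoffs that vanish on $B(x_j,r_j)$ and equal one outside $B(x_j,2r_j)$. This produces compactly supported Lipschitz functions $0\le\psi_l\le1$ on $\Sigma$ with
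\[
 \psi_l\to1\text{ pointwise},\qquad\int_\Sigma|\nabla\psi_l|^4\to0 .
\]
If $\Sing=\emptyset$, take $\psi_l=1$.

\medskip
\noindent\emph{Step 2: Almost harmonic forms.}
For $\eps>0$, let $v$ minimize $\int_\Sigma(|\beta+dv|^2+\eps v^2)$ over $W_0^{1,2}(\Sigma)$, and put $\xi=\xi_\eps=\beta|_\Sigma+dv$. Then $v$ is smooth, and
\begin{equation}\label{eq:xi}
 \dv\xi=\eps v,\qquad
 \int_\Sigma\bigl(|\xi|^2+\eps v^2\bigr)\le\int_\Sigma|\beta|^2,\qquad
 \int_\Sigma\xi\wedge\omega=\int_\Sigma\beta\wedge\omega .
\end{equation}
Because $\Sigma$ is minimal, $\dv(\beta|_\Sigma)$ is bounded. Comparing $v$ with its truncations shows that $|v|\le\eps^{-1}\sup|\dv(\beta|_\Sigma)|$.

\medskip
\noindent\emph{Step 3: The $L^4$ estimate.}
Fix $\eps$. In this step, constants may depend on $\eps$ but not on $l$. Write $\psi=\psi_l$, and set
\[
 I=\int_\Sigma\psi^4|\xi|^4,\qquad J=\int_\Sigma\psi^4|\nabla\xi|^2 .
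\]
Use $|\xi|^4=|\xi|^2\langle\xi,\beta+dv\rangle$ and integrate the term with $dv$ by parts. Since $v$ is bounded, H\"older's inequality gives
\[
 I\le C\bigl(I^{3/4}+I^{1/2}J^{1/2}+I^{3/4}\|\nabla\psi\|_{L^4}\bigr).
\]
Inequality \eqref{eq:bochner}, applied with $\psi^2$ in place of $\psi$, gives
\[
 J\le C\bigl(1+I^{1/2}\|\nabla\psi\|_{L^4}^2\bigr).
\]
Together these imply $I\le C(I^{1/2}+I^{3/4})$. So $I$ is bounded independently of $l$, and $\xi\in L^4(\Sigma)$.

\medskip
\noindent\emph{Step 4: Regularity.}
By Steps 1 and 3, $\int_\Sigma|\nabla\psi_l|^2|\xi_\eps|^2\to0$ as $l\to\infty$. Passing to the limit in \eqref{eq:bochner} and using \eqref{eq:xi}, we find
\[
 \int_\Sigma\bigl(|\nabla\xi_\eps|^2+|A|^2|\xi_\eps|^2\bigr)\le C_n'\,\eps\int_\Sigma|\beta|^2 .
\]
Along a sequence $\eps\to0$, the forms $\xi_\eps$ converge weakly in $L^2$ to a parallel form $\xi_0$ with $|A||\xi_0|=0$. The last identity in \eqref{eq:xi} shows that $\xi_0\ne0$. Hence $A=0$ on $\Sigma$.

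Every tangent cone of $\overline\Sigma$ is therefore a minimizing hypercone with totally geodesic regular part. Its singular set has codimension at least seven, so by the constancy theorem it is a union of hyperplanes. Two distinct hyperplanes would meet in too large a set, so there is only one. By the regularity theorem, $\overline\Sigma$ is smooth.
\end{proof}

We finish with the foliation argument familiar from \cite{BBN,CKL}.

\begin{proof}[Proof of Theorem~\ref{A} for $m=2$]
Let $\Sigma$ be given by Proposition~\ref{prop:smooth}. Call an immersion $\Sigma\to N$ \emph{minimizing} if it is homotopic to the inclusion and has the same area. Such an immersion is minimal and stable.

Apply Lemma~\ref{lem:bochner} to a minimizing immersion, with $\psi=1$, $V=0$, and $\xi$ the harmonic representative of the pullback of $[\beta]$. This form is nonzero because $\int_\Sigma\beta\wedge\omega\ne0$. We find that $\xi$ is parallel and $A=0$. By \eqref{eq:gauss} with $e=\xi/|\xi|$, we get $\Ric(\nu,\nu)\ge0$. Stability then forces $\Ric(\nu,\nu)=0$, so the Jacobi operator is the Laplacian.

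The implicit function theorem now embeds the immersion in a family $\Sigma_t$ with constant mean curvatures $H(t)$ and normal speeds $\varphi_t>0$, where $H(0)=0$. These satisfy
\begin{equation}\label{eq:cmc}
 -\Delta\varphi_t-\bigl(|A|^2+\Ric(\nu,\nu)\bigr)\varphi_t=H'(t).
\end{equation}
Thus \eqref{eq:stab2} holds on $\Sigma_t$ with $V=H'(t)/\varphi_t$. Apply Lemma~\ref{lem:bochner} again, with $\psi=1$ and the harmonic representative of $[\beta]$ on $\Sigma_t$. It gives $H'(t)\le CH(t)^2$ for small $|t|$.

Since $H(0)=0$, it follows that $tH(t)\le0$. So the area of $\Sigma_t$ is at most that of $\Sigma_0$, and every $\Sigma_t$ is minimizing. Each $\Sigma_t$ is then totally geodesic with $\Ric(\nu,\nu)=0$, and $\varphi_t$ is constant on $\Sigma_t$ by \eqref{eq:cmc}. In other words, the normal exponential map of any minimizing immersion is a local isometry from the product $\Sigma\times(-\delta,\delta)$, for some $\delta>0$.

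Consider the normal exponential map of the original hypersurface $\Sigma$. The set of $t\ge0$ for which it is a local isometry on $\Sigma\times[-t,t]$ is closed. It is also open, because the leaves at $\pm t$ are minimizing immersions. We obtain a local isometry $\Sigma\times\R\to N$, which is a covering by completeness. Finally, $\Ric_\Sigma(e,e)=C_2(\partial_t,e)\ge0$ for every unit vector $e$ tangent to $\Sigma$. Hence $\Ric_g\ge0$.
\end{proof}

\section*{Appendix}

Here we prove Proposition~\ref{prop:bubble}. We use the following regularity theorem; see \cite[Part III]{Maggi} and, for the Riemannian setting, \cite{Morgan}. Suppose that a set in a Riemannian $n$-manifold locally minimizes perimeter plus the integral of a smooth function. Then it has an open representative whose boundary is a smooth hypersurface outside a closed set of dimension at most $n-8$, and this set is empty for $n\le7$.

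\begin{proof}[Proof of Proposition~\ref{prop:bubble}]
Choose a smooth domain $U'$ with $U\Subset U'\Subset N$. For large $T$, let $\gamma$ be a smooth nondecreasing odd function that is the identity on $[-T,T]$ and is locally constant outside $[-2T,2T]$. Then $\bar h=\gamma\circ h$ is smooth and bounded. By compactness in $BV$, the functional
\[
 \mathcal A(\Omega)=\int_{U'\cap\partial^*\Omega}e^{-f}-\int_\Omega\bar h\,e^{-f}
\]
has a minimizer among all sets $\Omega\subset U'$ of finite perimeter. The first term is the perimeter for the metric $e^{-2f/(n-1)}g$. So the regularity theorem applies in $U'$, and it gives (2).

By \eqref{eq:tame}, the function $(1+|h|)^{-1/2}$ is Lipschitz on $\overline{U'}$. Hence there is $c>0$, independent of $T$, with the following property for large $T$. If $x\in U$ and $h(x)\ge T$, then $\bar h\ge T/8$ on the ball $B(x,cT^{-1/2})\Subset U'$.

Choose $r$ between $\frac c2T^{-1/2}$ and $cT^{-1/2}$ such that the boundary of $B=B(x,r)$ meets $\partial^*\Omega$ in a set of zero area. The vector field $Y=\nabla d(x,\cdot)^2/(2r)$ satisfies $|Y|\le1$ on $B$ and is the outer unit normal on $\partial B$. For large $T$,
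\[
 e^f\dv(e^{-f}Y)\le\frac{2n}{r}<\frac T8\qquad\text{on }B .
\]
The divergence theorem on $B\setminus\Omega$ gives
\[
 0\le\mathcal A(\Omega\cup B)-\mathcal A(\Omega)
 \le\int_{B\setminus\Omega}\bigl(\dv(e^{-f}Y)-\bar h\,e^{-f}\bigr).
\]
The integrand is negative, so $B\setminus\Omega$ has measure zero and $x$ is an interior point of $\Omega$. The same argument for the complement treats the points with $h(x)\le-T$. Replacing $\Omega$ by $\Omega\cap U$ gives (1).

In particular, $\bar h=h$ near $\Sigma$. The first variation of $\mathcal A$ yields $H-\partial_\nu f=h$. The second variation yields
\[
 \int_\Sigma e^{-f}\Bigl(|\nabla\psi|^2-\bigl(|A|^2+\Ric(\nu,\nu)+\nabla^2f(\nu,\nu)+\partial_\nu h\bigr)\psi^2\Bigr)\ge0
\]
for all $\psi\in C_c^\infty(\Sigma)$. On a closed component of $\Sigma$, a first eigenfunction of this quadratic form satisfies \eqref{eq:stable}. On a noncompact component, the exhaustion argument of Fischer-Colbrie--Schoen \cite[Theorem 1]{FCS}, which does not use completeness, gives a positive function that satisfies \eqref{eq:stable} with equality.
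\end{proof}

\end{document}
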